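\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bC}{\mathbf C}

\title[Robustly universal surface diffeomorphisms]{On robustly universal surface diffeomorphisms and the finiteness of physical measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, on every closed surface and for every sufficiently large $r$, including $r=\infty$, a $C^r$-open set of diffeomorphisms all of which are universal: their renormalized iterates approximate every orientation-preserving embedding of the disc. Every map in this set has infinitely many sinks and infinitely many physical measures of positive entropy. It follows that Palis' conjecture on the density of systems with finitely many attractors fails, in high regularity, on every closed manifold of dimension at least two. The open set is obtained from an attracting fixed point of a renormalization operator.
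\end{abstract}

\maketitle

\section{Introduction}

An invariant probability is \emph{physical} if its basin, the set of points whose time averages converge to it, has positive volume. An Axiom A diffeomorphism of class $C^2$ has finitely many physical measures, and their basins cover almost all of the manifold \cite{Bowen}. Palis \cite{Palis} conjectured that this picture is dense: every diffeomorphism should be $C^r$-approximable by one with finitely many attractors, carrying physical measures whose basins cover almost every point.

Much of the evidence comes from open classes of non-hyperbolic maps in which finiteness can be proved. Among them are the mostly contracting diffeomorphisms \cite{BV,And} and the mostly expanding ones, which Andersson and V\'asquez \cite{AV} introduced as a robust version of the setting of \cite{ABV}. See \cite{CM,COSY} for recent extensions.

In the other direction, Newhouse \cite{New} found open sets in which a \emph{generic} diffeomorphism has infinitely many sinks. Berger \cite{Ber1,Ber2} obtained infinitely many sinks at all parameters of locally generic families, for diffeomorphisms in dimension at least three and for non-invertible surface maps; see also \cite{BCP}. In these arguments each new sink requires a new perturbation, so they leave room for a dense set of maps with finitely many attractors. For surface diffeomorphisms, the results of \cite{TY,GK} even suggest that infinitely many sinks should be rare.

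We show that on a surface \emph{every} diffeomorphism in an open set may have infinitely many attractors. This comes from a stronger property.

\subsection{Universal diffeomorphisms}

Let $M$ be a closed surface and let $\mathbb D\subset\R^2$ be the closed unit disc.

\begin{defi}
A \textbf{renormalized iterate} of $g\in\Diff^r(M)$ is a map $\chi^{-1}\circ g^i\circ\chi|_{\mathbb D}$, where $i\ge1$ and $\chi:\R^2\to M$ is a smooth embedding whose image contains $g^i(\chi(\mathbb D))$. We call $g$ \textbf{$C^r$-universal} if every orientation-preserving $C^r$ embedding $\mathbb D\to\R^2$ is a $C^r$ limit of renormalized iterates of $g$.
\end{defi}

This notion is due to Bonatti and D\'iaz \cite{BD} and to Turaev \cite{Tur}, who proved that it is locally generic, in the $C^1$ topology in dimension three and in the $C^r$ topology on surfaces, respectively. For recent work on the subject see \cite{MT}. Our first theorem says that universality can be robust.

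\begin{maintheorem}\label{A}
There is an integer $r_0$ such that, for every closed surface $M$, the space $\Diff^{r_0}(M)$ contains a non-empty open set $\mathcal U$ with the following property. Every $g\in\mathcal U$ of class $C^r$, $r_0\le r\le\infty$, is $C^r$-universal.
\end{maintheorem}

Throughout, $r$ is an integer or $\infty$.

\subsection{Universality and the number of physical measures}

A universal map displays every robust phenomenon of the disc. Hence:

\begin{maintheorem}\label{B}
Let $M$ be a closed manifold with $\dim M\ge2$, and let $r_0\le r\le\infty$. There is a non-empty open subset of $\Diff^r(M)$ in which every diffeomorphism has infinitely many hyperbolic sinks and infinitely many non-trivial hyperbolic attractors. In particular, each of them has infinitely many physical measures of positive entropy.
\end{maintheorem}

Thus Palis' conjecture is false for $r\ge r_0$. The range of dimensions is optimal, since Morse--Smale maps are dense among circle diffeomorphisms. As the set is open, finiteness is not typical in any probabilistic sense either. We have not computed $r_0$, and the proof says nothing about the conjecture in low regularity, such as $C^1$ or $C^2$.

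\subsection{An attracting fixed point of renormalization}

The examples are built from a \emph{circuit}: a finite family of maps between pieces of finitely many squares. A perturbation of a circuit is described by a finite family $X$ of vector fields, called an \emph{error}. We say that $X$ \emph{induces} $X'$ if the circuit with error $X'$ is, in suitable coordinates, a system of return maps of the circuit with error $X$. Precise definitions are in Section~\ref{sec:pre}.

\begin{maintheorem}\label{C}
Let $\bC$ be the circuit constructed in Section~\ref{sec:circuit}, with a suitable choice of its parameters. There are $r_0$ and $\varepsilon>0$ such that every error $X$ on $\bC$ with $\|X\|_{r_0}<\varepsilon$ induces errors $X^j$, $j\ge1$, satisfying
$$\|X^j\|_{r_0}\le2^{-j}\|X\|_{r_0}.$$
If $X$ is of class $C^r$, $r\ge r_0$, then $X^j\to0$ in the $C^r$ topology.
\end{maintheorem}

Renormalization usually magnifies some perturbations, because it magnifies space. Here every return orbit passes many times near the same places with different derivatives, and these are arranged so that the first order effects of any smooth perturbation cancel. The main difficulty is that the mechanism which arranges the cancellation is itself perturbed, and must itself be reproduced by the return maps.

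Several ideas are borrowed. Storing symbols in the coordinates of a planar map goes back to Moore \cite{Moore}. Robustness through self-simulation is the principle of G\'acs' cellular automata \cite{Gacs}. The cancellation of systematic errors along well chosen words is known in quantum control as dynamical decoupling \cite{VKL}, and Section~\ref{sec:words} is an analogue for planar maps of the self-correcting sequences of \cite{BG}. No result of these four papers is used.

Section~\ref{sec:pre} introduces circuits and errors. In Section~\ref{sec:words} we find words that correct their own errors, and in Section~\ref{sec:circuit} we assemble them into a circuit that simulates itself. Theorem~\ref{C} is proved in Section~\ref{sec:C}, and Theorems~\ref{A} and~\ref{B} in Section~\ref{sec:AB}.

\section{Preliminaries}\label{sec:pre}

The plane carries the maximum norm, and $B=[-1,1]^2$. We write $\|\cdot\|_j$ for the $C^j$ norm, and $\gamma^*X=(D\gamma)^{-1}\,X\circ\gamma$ for the pullback of a vector field. Embeddings of compact sets are assumed to extend to a neighbourhood.

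\subsection{Gates and words}

Let $P_t(x,y)=(x/(1+tx),y)$ be the flow of $-x^2\partial_x$. The \emph{gates} are the maps
\begin{gather*}
J(x,y)=(-y,x),\qquad H(x,y)=(x/2,y),\qquad S(x,y)=(x,y+x),\\
T(x,y)=(x+\tfrac14,y),\qquad P=P_{1/4},
\end{gather*}
and their inverses. They form a set $\Sigma$ of ten elements. The natural domain $D_s$ of a gate $s$ is $\R^2$, except that $D_{P^{\pm1}}=\{\pm x>-4\}$. The set $K_s=B\cap s^{-1}(B)$ is a convex polygon containing $\frac12B$.

A word $w=s_1\cdots s_j$ is read from left to right, and gives the map $[w]=s_j\circ\dots\circ s_1$. It is \emph{defined} at a point if each letter $s_i$ is applied inside $D_{s_i}$. A map written as a composition of gates is also regarded as a word. An example is $Z=H\circ J\circ H\circ J^{-1}=\frac12\id$.

\begin{lema}\label{two}
There are a word $\psi$ and a power of two $\beta\le\frac14$ such that $\psi$ is defined on the two squares $(\pm\frac12,0)+\beta B$, fixes their centres, and satisfies $\|D[\psi]\|\le\frac12$ on them.
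\end{lema}

\begin{proof}
We have $P_{-t}\circ S\circ P_t(x,y)=(x,y+x/(1+tx))$. Using $t=0,\pm1$ we get a word, defined for $|x|<1$, for the map $(x,y+\varphi(x))$, where
$$\varphi(x)=40x-\frac{9x}{1+x}-\frac{9x}{1-x}.$$
Here $\varphi(\pm\frac12)=\pm8$ and $\varphi'(\pm\frac12)=0$. Follow it by the linear map
$$J\circ H^2\circ J^{-1}\circ S\circ H^4\circ J^{-1}(x,y)=\Big(\frac y{16},\frac y{64}-\frac x4\Big).$$
The result fixes $(\pm\frac12,0)$, with derivative of norm $17/64$.
\end{proof}

Put $\kappa_\pm(x,y)=(\pm\frac12+\beta x,y)$ and $\iota_\pm(x,y)=(x,\pm\frac12+\beta y)$. Then $\kappa_\pm$ is a power of $H$ followed by $T^{\pm2}$, we have $\iota_\pm=J\kappa_\pm J^{-1}$, and the $\kappa$'s commute with the $\iota$'s. For a string of signs $u$ let $\kappa_u=\kappa_{u_1}\circ\dots\circ\kappa_{u_j}$, and define $\iota_u$ likewise.

Identify the twelve \emph{symbols} of $\Sigma\cup\{\diamond,\#\}$ with distinct strings of four signs. An \emph{address} is a finite string $u$ of symbols other than $\#$, and $\bar u$ is the same string of symbols in reverse order. We set
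$$\kappa^u=\kappa_{u\#},\qquad\iota^u=\iota_{u\#}.$$
So $\kappa^u(B)$ is a vertical strip and $\iota^u(B)$ is a horizontal strip. One may think of the point $\iota^u(v)$ as storing both the address $u$ and the point $v\in B$.

\subsection{Circuits}

A \emph{type} has input ports, output ports and \emph{branches}. A branch $b$ goes from an input port to an output port. It consists of a convex polygon $K$ and two embeddings $\alpha,\omega:K\to B$, and it acts by $f_b=\omega\circ\alpha^{-1}$ on $\alpha(K)$. We use thirteen types.
\begin{itemize}
\item A \emph{gate} $s$ has one input, one output, and one branch, with $K=K_s$, $\alpha=\id$ and $\omega=s$.
\item The \emph{split} has one input and two outputs $\pm$. The branch to the output $\pm$ has $K=B$ and $\alpha=\omega=\kappa_\pm$.
\item The \emph{merge} is the split with inputs and outputs exchanged.
\item The \emph{table} depends on an integer $N$ and an involution $\pi$ of $\Sigma^{N+2}$, both chosen later. It has one input, one output, and one branch for each $p\in\Sigma^{N+2}$, with $K=B$, $\alpha=\kappa^p$ and $\omega=\kappa^{\pi(p)}$.
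\end{itemize}
Branches leaving the same port have disjoint domains, and branches reaching the same port have disjoint images. Every type $t$ has an inverse type $\bar t$. The table is its own inverse.

A \emph{circuit} is a finite set of \emph{nodes}, each of a given type, together with \emph{wires}. Each port of each node belongs to exactly one wire. A wire either joins an output port to an input port, or has a single port, which is then called \emph{free}. A branch of the circuit is a branch of one of its nodes, and so it goes from a wire to a wire. A \emph{path} is a sequence of branches, each starting at the wire where the previous one ends. The inverse of a circuit is obtained by inverting all types and reversing all wires. A circuit \emph{with the ports of $t$} is one in which some free ports have been identified with the ports of $t$; it can be substituted for a node of type $t$. A word is regarded as a chain of gate nodes.

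Let $b_1,\dots,b_j$ be a path, with data $(K_i,\alpha_i,\omega_i)$, and let $\gamma$ be a smooth embedding of a compact set $K$. The \emph{frames} of the path, starting from $\gamma$, are
$$\gamma_1=\alpha_1^{-1}\gamma,\qquad\gamma_{i+1}=\alpha_{i+1}^{-1}\omega_i\gamma_i.$$
The path \emph{carries} $\gamma$ to $\gamma'=\omega_j\gamma_j$ if $\gamma_i(K)\subset K_i$ for all $i$. It does so \emph{strictly} if $\gamma_i(K)\subset\operatorname{int}K_i$ for all $i$.

\subsection{Errors}

An \emph{error} $X$ assigns to each branch $b$ of the circuit a vector field $X_b$ on its polygon. Its norm is the largest of the norms of the $X_b$. The perturbed branch is
$$f_b^X=\omega\circ(\id+X_b)\circ\alpha^{-1}.$$
If a path strictly carries $\gamma$ to $\gamma'$ and $X$ is small, then near $K$
\begin{equation}\label{comp}
f^X_{b_j}\circ\dots\circ f^X_{b_1}\circ\gamma=\gamma'\circ\phi_j\circ\dots\circ\phi_1,
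\qquad\phi_i=\gamma_i^{-1}\circ(\id+X_{b_i})\circ\gamma_i.
\end{equation}
The first order term $\sum_i\gamma_i^*X_{b_i}$ is the \emph{response} of the path. Responses add under concatenation. Replacing $\gamma$ by $\gamma\circ\eta$ pulls the response back by $\eta$.

Given a vector field $Y_e$ on $B$ for each wire $e$, the \emph{coboundary} $\delta Y$ is the error
$$(\delta Y)_b=\omega^*Y_{e'}-\alpha^*Y_e\qquad(b\text{ a branch from $e$ to $e'$}).$$
It is the first order effect of a change of coordinates. The response to $\delta Y$ of a path from $e$ to $e'$ telescopes to $\gamma'^*Y_{e'}-\gamma^*Y_e$.

We say that $X$ \emph{induces} $X'$ if the following holds. To each wire $e$ correspond a wire $\hat e$ and a $C^\infty$ diffeomorphism $\Theta_e$ of $\R^2$. To each branch $b$ from $e$ to $e'$ corresponds a non-empty path $b_1,\dots,b_j$ from $\hat e$ to $\hat e'$ such that
$$\Theta_{e'}\circ f_b^{X'}=f^X_{b_j}\circ\dots\circ f^X_{b_1}\circ\Theta_e\quad\text{on }\alpha(K),$$
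each map being applied within its domain. This relation is transitive.

\subsection{Orders of magnitude}

The construction depends on an integer $k\ge2$ and on a small number $\ell=2^{-n}$. In the end $r_0=2k$. All statements hold for $\ell$ small enough in terms of $k$. ``Fixed'' means independent of $\ell$, and constants in $O(\cdot)$ may depend on $k$.

The letter $A$ denotes constants that \emph{depend neither on $k$ nor on $\ell$}. It may change from one occurrence to the next. A quantity is \emph{moderate} if it is at most $\ell^{-A}$, and \emph{negligible} if it is at most $\ell^{k-A}$. Any constant depending on $k$ is moderate, being eventually less than $\ell^{-1}$. Only finitely many constants $A$ occur, and $k$ will be chosen larger than all of them.

An embedding $\gamma$ of a fixed compact convex set is \emph{bounded} if its derivatives of orders $1,\dots,2k$ are $O(1)$ and $\|(D\gamma)^{-1}\|_{2k}$ is moderate. It is \emph{small} if in addition these derivatives are $O(\ell)$. The composition of two bounded embeddings is bounded, and it is small if one of them is. The chain rule gives
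\begin{align}
\|\gamma^*X\|_j&\le\ell^{-A}\|X\|_j\quad(j\le2k)&&\text{if $\gamma$ is bounded},\label{bd}\\
\|\gamma^*X\|_{2k}&\le\ell^{-A}\|X\|_k+\ell^{k-A}\|X\|_{2k}&&\text{if $\gamma$ is small}.\label{sm}
\end{align}
If $\gamma$ is small and the $(k-1)$-jet of $X$ vanishes at a point of its image, then Taylor's formula gives
\begin{equation}\label{flat}
\|\gamma^*X\|_k\le\ell^{k-A}\|X\|_k.
\end{equation}
Finally, we put $\lambda=Z^n=\ell\,\id$ and $z=Z^{2n}=\ell^2\id$.

\section{Self-correcting words}\label{sec:words}

Let $\Sigma^+=\Sigma\cup\{I,\bar I\}$. The \emph{idle} letters $I,\bar I$ act as the identity of $D_I=D_{\bar I}=\R^2$. Later they will stand for splits, merges and tables. In this section an error is a family $X=(X_s)_{s\in\Sigma^+}$, so that all occurrences of a letter have the same error. The response of $w=s_1\cdots s_j$ is
$$E_w(X)=\sum_{i=1}^j[s_1\cdots s_{i-1}]^*X_{s_i},\qquad\text{so that}\qquad E_{ww'}=E_w+[w]^*E_{w'}.$$
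For a single vector field $Y$ we write $(\delta Y)_s=s^*Y-Y$.

\begin{prop}\label{words}
There are words $w_s$ in $\Sigma^+$, for $s\in\Sigma^+$, of moderate length, and a linear map $X\mapsto Y(X)$ from $C^k$ errors on $\frac12B$ to polynomial vector fields, with the following properties on each fixed compact convex set $K\subset D_s$.
\begin{enumerate}
\item $[w_s]\circ z=z\circ s$. The frames of $w_s$, starting from $z|_K$, are small and take values in $\frac13B$.
\item The field $Y=Y(X)$ satisfies $\|Y\|_{2k}\le\ell^{-A}\|X\|_k$ and
$$\|z^*E_{w_s}(X)-(s^*Y-Y)\|_k\le\ell^{k-A}\|X\|_k.$$
\item The word $w_I$ begins with the letter $I$, and its idle letters are $I,\bar I,I,\dots,\bar I,I$. The word $w_{\bar I}$ ends with the letter $\bar I$, and its idle letters are $\bar I,I,\bar I,\dots,I,\bar I$.
\end{enumerate}
\end{prop}

We first reduce to a finite-dimensional space of errors by working at a small scale. We then cancel these errors to order $k$ at the origin, and pass to a small scale once more. We may assume that all compact sets $K$ contain $0$.

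\subsection{Reduction to finite dimension}

The word $S_\ell=H^{-n}\circ S\circ H^n$ gives the map $(x,y+\ell x)$. Define words $\tau_j$ by $\tau_0=T$ and
$$\tau_{j+1}=J^{-1}\circ\tau_j^{-1}\circ S_\ell\circ\tau_j\circ S_\ell^{-1}\circ J.$$
Then $[\tau_j]$ is the translation by $(\ell^j/4,0)$. For fixed $j$ the length of $\tau_j$ is $O(n)$. By induction, each prefix of $\tau_j^{\pm1}$ is an affine map which moves $0$ by at most $\frac14+O(\ell)$, and whose linear part has norm at most $1+O(\ell)$ and inverse $O(1/\ell)$.

Let $u_s=s$ if $s$ is linear or idle, $u_{T^{\pm1}}=\tau_1^{\pm1}$, and $u_{P^{\pm1}}=(P^{\pm1})^{1/\ell}$.

\begin{lema}\label{rescale}
On each fixed compact convex set $K\subset D_s$ we have $[u_s]\circ\lambda=\lambda\circ s$, and the frames of $u_s$, starting from $\lambda|_K$, are small and take values in $\frac13B$.

Moreover, there is a fixed finite-dimensional space $W$ of errors, whose components are analytic on $D_s$ and polynomial for $s\ne P^{\pm1}$, and there is a linear map $X\mapsto\hat X\in W$ of moderate norm on $C^k$ errors, such that on each such $K$
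$$\|\lambda^*E_{u_s}(X)-\hat X_s\|_k\le\ell^{k-A}\|X\|_k.$$
\end{lema}

\begin{proof}
The frames of $u_{P^{\pm1}}$ are $\lambda\circ P_{\pm i\ell/4}$, $0\le i<1/\ell$. The other frames are affine and were described above. This proves the first part.

In each term $\gamma_i^*X_{s_i}$ of the response, replace $X_{s_i}$ by its Taylor polynomial of degree $k-1$ at $\gamma_i(0)$. By \eqref{flat} the total change is at most $\ell^{k-A}\|X\|_k$. For $s\ne P^{\pm1}$ the result is a polynomial of degree less than $k$, which we call $\hat X_s$.

For $s=P^{\pm1}$ the result is $\sum_{0\le i<1/\ell}F(i\ell)$, where $F(t)=P_{\pm t/4}^*U$ and $U$ is a polynomial field of degree less than $k$ and norm $O(\|X\|_k/\ell)$. By the Euler--Maclaurin formula, this sum is within $O(\ell^k\|U\|)$, in $C^k(K)$, of a linear combination of
$$\int_0^1F(t)\,dt\qquad\text{and}\qquad F^{(j)}(1)-F^{(j)}(0),\quad0\le j\le k,$$
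with coefficients $O(1/\ell)$. As $U$ varies, these fields span a fixed finite-dimensional space of analytic fields on $D_s$.
\end{proof}

\subsection{Responses of loops}

A \emph{loop} is a word $c$, defined at $0$, such that $[c]=\id$ near $0$ and whose idle letters, if any, are $\bar I,I,\dots,\bar I,I$. Let $W_0$ be the space of those $X\in W$ for which $E_c(X)=0$ near $0$ for every loop $c$. Fix a complement $W'$ of $W_0$ in $W$.

\begin{lema}\label{rigid}
Every $X\in W_0$ equals $\delta Y$ for a unique polynomial field $Y$.
\end{lema}

\begin{proof}
If two words $w,w'$ in $\Sigma$ are defined at $0$ and agree near $0$, then the loops $ww'^{-1}$ and $w'w'^{-1}$ show that they have the same response. So on the group $\Gamma$ generated by the affine gates we obtain polynomial fields $E(\gamma)$ with $E(\eta\circ\gamma)=E(\gamma)+\gamma^*E(\eta)$. This group contains all dyadic translations. It leaves no non-zero polynomial field invariant, which gives uniqueness.

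For existence we subtract polynomial coboundaries from $X$ until nothing remains. Let $T'=JTJ^{-1}$. The difference operator $T^*-1$ is onto on polynomials, so we may assume $E(T)=0$. As $T'$ commutes with $T$, the field $E(T')$ then depends on $y$ alone. Subtracting the coboundary of a field depending on $y$ alone, we also get $E(T')=0$.

A dyadic translation $\gamma$ commutes with $T$ and $T'$, so $E(\gamma)$ is constant. A power of $\gamma$ lies in the group generated by $T$ and $T'$, so $E(\gamma)=0$. Dyadic translations form a normal subgroup of $\Gamma$. Hence $E(\gamma)$ is translation invariant, that is constant, for every $\gamma\in\Gamma$. Since $Z^*$ doubles constant fields, we can subtract the coboundary of a constant field and get $E(Z)=0$. The linear gates commute with $Z$, so $E$ vanishes on them too. Thus $E=0$ on $\Gamma$.

Now $P$ commutes with $T'$ and with $(x,y/2)$, so the analytic field $X_P$ is invariant under both maps. This forces $X_P=a(x)\partial_x$. The relation $Z\circ P\circ Z^{-1}=P^2$ gives
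$$\tfrac12a(2x)\partial_x=X_P+P^*X_P.$$
The lowest order term of a non-zero solution has degree two, and $x^2\partial_x$ is a solution. So $X_P=a_2x^2\partial_x$. The relation
$$P^4\circ T^4=T^2\circ H^2\circ P^2,$$
both sides of which send $x$ to $(x+1)/(x+2)$, gives $4a_2(x+1)^2=2a_2x^2$. Hence $X_P=0$, and then $X_{P^{-1}}=0$.

Finally, the loops $\bar IwIw^{-1}$ give $X_{\bar I}+\gamma^*X_I=0$ for all $\gamma\in\Gamma$. So $X_I$ is invariant, and $X_I=X_{\bar I}=0$.
\end{proof}

\begin{lema}\label{lie}
A vector space of polynomial fields which contains a non-zero constant field, and is invariant under brackets with $x\partial_y$, $y\partial_x$ and $y^2\partial_y$, contains all polynomial fields.
\end{lema}

\begin{proof}
The first two fields generate $\mathfrak{sl}_2$, so the space contains all constants. The homogeneous fields of degree $d\ge1$ are the sum of two non-isomorphic irreducible $\mathfrak{sl}_2$-modules: the divergence-free fields and the multiples of $x\partial_x+y\partial_y$. The field $[y^2\partial_y,x^{d-1}\partial_y]=-2x^{d-1}y\partial_y$ belongs to neither. We conclude by induction on $d$.
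\end{proof}

Let $\cJ_d$ be the space of $d$-jets of vector fields at $0$. A loop $c$ defines $\xi_c\in\Hom(W',\cJ_d)$, which sends $X$ to the jet of $E_c(X)$. Concatenation adds these elements. We cannot subtract them, since the errors of a gate and of its inverse are unrelated. The next lemma shows that there is no need to.

\begin{lema}\label{cone}
For every $d$, the convex cone generated by the $\xi_c$ is all of $\Hom(W',\cJ_d)$.
\end{lema}

\begin{proof}
Let $\mathcal C$ be the closure of the cone, and consider the vector space $\mathcal V=\mathcal C\cap(-\mathcal C)$. A dense convex subset of a finite-dimensional space is the whole space, so it suffices to prove that $\mathcal V$ is everything.

Let $w$ be a word in $\Sigma$ which is defined at $0$ and fixes it. The loop $wc^jw^{-1}$ has response $E_{ww^{-1}}+j[w]^*E_c$. Dividing by $j$ and letting $j\to\infty$, we see that $[w]^*$ preserves $\mathcal C$, and hence $\mathcal V$.

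Write the constant term of $\xi_c$ as $\xi^0=\varphi_1\otimes\partial_x+\varphi_2\otimes\partial_y$, with $\varphi_1,\varphi_2$ linear forms on $W'$. Since $2^{-j}(Z^j)^*\xi_c\to\xi^0$ and $(J^2)^*\xi^0=-\xi^0$, we have $\xi^0\in\mathcal V$. Applying $H^*$ shows that each of its two summands is in $\mathcal V$. The maps $S$, $JSJ^{-1}$ and $JPJ^{-1}$ act unipotently on $\cJ_d$, so their logarithms preserve $\mathcal V$. Up to non-zero factors, these logarithms are the brackets with $x\partial_y$, $y\partial_x$ and $y^2\partial_y$. By Lemma~\ref{lie}, $\varphi_i\otimes\cJ_d\subset\mathcal V$ for $i=1,2$.

It remains to see that the forms $\varphi_i$, taken over all loops, span the dual of $W'$. Suppose that $E_c(X)(0)=0$ for every loop. Given a loop $c$ and a word $w$ for a small dyadic translation by $v$, compare the loops $wcw^{-1}$ and $ww^{-1}$. We get $E_c(X)(v)=0$. By continuity, $X\in W_0$.
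\end{proof}

\begin{lema}\label{digits}
If $\xi\in\Hom(W',\cJ_k)$ has moderate norm, there is a loop $c$ of moderate length with $\xi_c-\xi=O(\ell^k)$. It is defined on a fixed neighbourhood of $0$, where its frames are bounded and take values in fixed compact subsets of the natural domains.
\end{lema}

\begin{proof}
By Lemma~\ref{cone}, finitely many fixed loops $c_i$ generate $\Hom(W',\cJ_{k+1})$ as a cone. Let $\xi_i(t)\in\Hom(W',\cJ_k)$ be the $k$-jet of $E_{c_i}$ at $(t,0)$. Each of the families $\xi_i(0)$ and $\xi_i'(0)$ generates $\Hom(W',\cJ_k)$ as a cone. We take
$$c=\prod_ic_i^{\,n_{i0}}\ \prod_{j=1}^k\Big(\tau_j\prod_ic_i^{\,n_{ij}}\ \tau_j^{-1}\Big).$$
With $n_i=\sum_{j\ge0}n_{ij}$ we have
$$\xi_c=\sum_{j=1}^k\xi_{\tau_j\tau_j^{-1}}+\sum_in_i\,\xi_i(0)+\sum_{j=1}^k\sum_in_{ij}\big(\xi_i(\ell^j/4)-\xi_i(0)\big).$$
The first sum is moderate and independent of the exponents. The $\xi_i(0)$ satisfy a linear relation with positive coefficients. So we can choose moderate integers $n_i\ge\ell^{-2}$ such that the first two sums add up to $\xi+O(1)$.

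Next we treat $j=1,\dots,k$ in turn. If the discrepancy left so far is $O(\ell^{j-1})$, we choose integers $0\le n_{ij}=O(1/\ell)$ such that $\frac14\ell^j\sum_in_{ij}\xi_i'(0)$ cancels it up to $O(\ell^j)$. The Taylor remainder is $O(\ell^{2j-1})$, so the new discrepancy is $O(\ell^j)$. Finally $n_{i0}=n_i-\sum_{j\ge1}n_{ij}$ is positive. The claim on frames follows from the description of the $\tau_j$, since the $c_i$ are fixed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{words}]
Let $v$ be a single letter or one of the words $\tau_1^{\pm1}$. Apply Lemma~\ref{digits} to minus the $k$-jet of $E_v|_{W'}$ at $0$, obtaining a loop $c_v$. Put $\tilde v=c_vv$, except that $\tilde I=Ic_I$. In all cases $E_{\tilde v}=E_{c_v}+E_v$. For a unit vector $X'\in W'$, the field $E_{\tilde v}(X')$ has moderate $C^k$ norm on a fixed neighbourhood of $0$, and its $k$-jet at $0$ is $O(\ell^k)$. By \eqref{bd} and \eqref{flat}, its pullback by a small embedding fixing $0$ is negligible in $C^k$.

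Each $u_s$ is one such word $v$, or is $v^{1/\ell}$ with $v=P^{\pm1}$. Let $\tilde u_s$ be obtained by replacing $v$ with $\tilde v$. Starting from $\lambda|_K$, the frame at the beginning of each $\tilde v$ is small and fixes $0$. Hence $[\tilde u_s]\circ\lambda=\lambda\circ s$ and
\begin{equation}\label{killed}
\|\lambda^*E_{\tilde u_s}(X')\|_k\le\ell^{k-A}\|X'\|\quad\text{on }K,\qquad X'\in W'.
\end{equation}

Let $w_s$ be obtained from $\tilde u_s$ by replacing each letter $s'$ with $u_{s'}$. Property (3) is clear, and (1) follows from Lemmas~\ref{rescale} and~\ref{digits}. Also
$$z^*E_{w_s}(X)=\lambda^*E_{\tilde u_s}\big((\lambda^*E_{u_{s'}}(X))_{s'\in\Sigma^+}\big).$$
By Lemma~\ref{rescale} this differs from $\lambda^*E_{\tilde u_s}(\hat X)$ by at most $\ell^{k-A}\|X\|_k$. By Lemma~\ref{rigid} we can write $\hat X=\delta Y_0+X'$ with $X'\in W'$, where $Y_0$ and $X'$ are fixed linear functions of $\hat X$. The first summand contributes exactly $s^*Y-Y$, where $Y=\lambda^*Y_0$. The second is controlled by \eqref{killed}.
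\end{proof}

\section{A circuit that simulates itself}\label{sec:circuit}

\subsection{Routines}

We first show how to operate on a point while an address is stored with it.

A split, followed on the output $\pm$ by the word $\kappa_\pm^{-1}$, carries $\kappa_\pm$ to $\id_B$. A binary tree of depth four of such circuits is a \emph{$\kappa$-reader}: for each symbol $a$, it carries $\kappa_a$ to $\id_B$ at an output labelled $a$. Conjugation by $J$ gives an \emph{$\iota$-reader}. The inverses of readers are \emph{writers}. We combine them in three ways.

\smallskip
\emph{Reversal.} Take an $\iota$-reader and a $\kappa$-writer. For each symbol $a\neq\#$, join the output $a$ of the reader to the input $a$ of the writer. Join the output of the writer to the input of the reader. We enter at the input $\#$ of the writer and leave at the output $\#$ of the reader. This circuit, called $\Rev$, moves symbols one at a time from the second coordinate to the first. It carries $\iota^u$ to $\kappa^{\bar u}$ for every address $u$.

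\smallskip
\emph{Appender.} Place a copy of $\Rev$ before each input $a\ne\#$ of a $\kappa$-writer, and $\Rev^{-1}$ after its output. From the input $a$, this carries $\iota^u$ to $\iota^{ua}$.

\smallskip
\emph{Carousel.} Suppose that for each $a\in\Sigma$ a circuit $C_a$ carries $\iota^u$ to $\iota^u\circ c_a$. Join the output $a$ of an $\iota$-reader, through $C_a$, to the input $a$ of an appender. Join the output of the appender to the input of the reader. One turn of this circuit carries $\iota^{au}$ to $\iota^{ua}\circ c_a$.

\smallskip
Consider a family of paths, with initial embeddings, indexed by $u\in\Sigma^N$. We call it \emph{regular} if all the paths have the same length $O(N^2)$ and the $i$-th frame has the form
\begin{equation}\label{reg}
v\mapsto\theta_i(u)+\Lambda_iv.
\end{equation}
Here $\Lambda_i$ is linear and independent of $u$, with $\|\Lambda_i\|\le2$ and $\|\Lambda_i^{-1}\|\le2^{O(N)}$, and $\theta_i(u)\in B$ is dyadic with denominator $2^{O(N^2)}$. The implied constants are absolute. The paths of $\Rev$ form a regular family, because the two signs are treated by words of equal length with equal linear parts.

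\begin{lema}\label{routine}
For each type $t$ there is a circuit $R_t$ with the ports of $t$, and with an absolutely bounded number of nodes, having the following property. For each branch $(K,\alpha,\omega)$ of $t$ and each string $u$ of symbols of $\Sigma$, a path between the corresponding ports carries $\iota^u\alpha$ to $\iota^u\omega$. For a given branch and a given length of $u$, these paths form a regular family.
\end{lema}

\begin{proof}
All types other than $S^{\pm1}$ and $J^{\pm1}$ act on the first coordinate only. For them $R_t$ is a single node of type $t$, and the only frame is $\iota^u$.

Let $u$ have length $N$, so that $\iota^u$ contracts the second coordinate by $\rho=\beta^{4N+4}$. Take the carousel in which every $C_a$ is the word $(\beta^4x,y)$. Enter at the input $\diamond$ of the appender, leave at the output $\diamond$ of the reader, and apply that word once more. This carries $\iota^u$ to $(x,y)\mapsto\iota^u(\rho x,y)$. Follow this circuit by a node $S^{\pm1}$ and then by the inverse circuit. The result is $R_{S^{\pm1}}$.

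The circuit $\Rev$ followed by a node $J$ carries $\iota^u$ to $\iota^{\bar u}J$, and its inverse carries $\iota^u$ to $\iota^{\bar u}J^{-1}$. To remove the reversal we use the identity
$$J=Z^{-2}\circ S\circ J\circ S\circ J^{-1}\circ S\circ Z^2.$$
The word on the right has an even number of letters $J^{\pm1}$, and its prefixes map $B$ into $B$. Executing its letters by the circuits just described gives $R_J$, whose inverse is $R_{J^{-1}}$.

For $t=S^{\pm1},J^{\pm1}$ the paths consist of $O(N)$ reversals and $O(N)$ other steps. All steps are affine with dyadic coefficients, and their linear parts do not depend on $u$. The linear part of a frame is made of the contraction due to at most $N+3$ stored symbols, a horizontal contraction by a factor at least $\rho$, and boundedly many gates. This bounds $\Lambda_i^{-1}$. Finally $\|\Lambda_i\|\le2$, since the frame maps $\frac12B$ into $B$.
\end{proof}

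\subsection{Gadgets}

From now on $N=A_0n$, where $A_0$ is an integer, independent of $k$ and $\ell$, to be chosen in Lemma~\ref{names}. The frames \eqref{reg} are then bounded. An error is \emph{uniform} if it is the same at all nodes of the same type.

\begin{lema}\label{gadget}
For each type $t$ there is a circuit $G_t$ with the ports of $t$, whose number of nodes is moderate and independent of $N$ and $\pi$, having the following properties.
\begin{enumerate}
\item For each branch $(K,\alpha,\omega)$ of $t$, a path of moderate length between the corresponding ports strictly carries $z\alpha$ to $z\omega$, with small frames.
\item The response of this path to a uniform error $X$ is within $\ell^{k-A}\|X\|_k$ of $\omega^*Y-\alpha^*Y$ in the $C^k$ norm. Here $Y=Y(X)$ is given by Proposition~\ref{words}, applied to the errors of the gates and $X_I=X_{\bar I}=0$.
\end{enumerate}
\end{lema}

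\begin{proof}
For a gate $s$, let $G_s$ be the word $w_s$ with its idle letters deleted. By Proposition~\ref{words}, (1) and (2) hold on any fixed compact convex subset of $D_s$.

For the other types we use \emph{calls}. A call of $t$ is one node of type $t$, with the word $z^{-1}$ before each input and the word $z$ after each output. On $\frac12B$, it strictly carries $z\alpha$ to $z\omega$, with bounded frames. Calls and the gadgets already built thus all act in the coordinate $z$. We assemble the remaining gadgets from these two kinds of pieces: \emph{in the descriptions below, every node outside a call is to be replaced by its gadget}, and the common left factor $z$ is omitted.

\smallskip
\emph{Split.} Let $\Psi$ be the word $(x,\beta y)$ followed by $\psi^{2n}$, with $\psi$ as in Lemma~\ref{two}. Then
$$\Psi\circ\kappa_\pm=\kappa_\pm\circ z\circ\eta_\pm,\qquad\eta_\pm:B\to B.$$
The maps $\eta_\pm$ and the frames of $\Psi$ are bounded. Indeed, by induction on the order, the derivatives of $[\psi]^i$ of any fixed positive order are $O(2^{-i})$ on the two squares. The inverse of its differential has $C^{2k}$ norm $O(i^{2k}A^i)$, which is moderate for $i\le2n$.

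The gadget applies $\Psi$, then executes $w_I$, then applies $\Psi^{-1}$. The first letter $I$ of $w_I$ is a call of the split. From then on there are two chains, one on each output $\pm$. In the chain $\pm$, a gate $s$ of $w_I$ is executed by the word $\kappa_\pm\circ s\circ\kappa_\pm^{-1}$. A letter $I$ is a call of a split, left through the output $\pm$. A letter $\bar I$ is a call of a merge, entered through the input $\pm$. Unused ports stay free.

\smallskip
\emph{Merge.} We do the same with $w_{\bar I}$. There are now two chains from the start, and they meet at the last letter $\bar I$.

\smallskip
\emph{Table.} We execute the word $z$, then $w_I$, then $z^{-1}$. A gate $s$ is executed by the sequence $\Rev^{-1}$, $R_s$, $\Rev$, which carries $\kappa^p$ to $\kappa^ps$ for every $p$. Each idle letter is a call of the table. Starting from $\kappa^p$, Proposition~\ref{words}(3) shows that every $I$ uses the branch $p$, every $\bar I$ uses the branch $\pi(p)$, and the path ends at $\kappa^{\pi(p)}$.

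\smallskip
In all three cases each frame is a composition of an absolutely bounded number of bounded embeddings. One of them is small: it is a frame of a gate gadget or, inside a call, a frame of $w_I$ or $w_{\bar I}$. This gives (1).

Fix a branch and a uniform error. Each of the smaller gadgets has response $\delta Y$, up to $\ell^{k-A}\|X\|_k$. All calls that execute the letter $I$ have the same response on $\frac12B$, which we write as $\delta Y+X'_I$. Define $X'_{\bar I}$ likewise, and put $X'_s=0$ for $s\in\Sigma$. Then $\|X'\|_k\le\ell^{-A}\|X\|_k$. The terms $\delta Y$ telescope to $\omega^*Y-\alpha^*Y$. What remains is $\eta^*z^*E_w(X')$, where $w$ is $w_I$ or $w_{\bar I}$, and $\eta$ is $\eta_\pm$ or the identity. As idle letters act trivially, Proposition~\ref{words}(2) bounds this by $\ell^{k-A}\|X\|_k$.
\end{proof}

\subsection{The circuit}

The thirteen types have $28$ ports altogether. Give them distinct \emph{labels} in $\Sigma^2$. The \emph{program} is the following circuit, which begins and ends at a wire $e_0$.
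\begin{enumerate}
\item A tree of $\iota$-readers reads two symbols. Its outputs are indexed by $\Sigma^2$.
\item There is one copy of each routine $R_t$. Its input port with label $a$ is joined to the output $a$ of stage (1).
\item A tree of $\iota$-writers writes two symbols. Its input $a'$ is joined to the output port of stage (2) with label $a'$.
\item A node $J^{-1}$, a table and a node $J$ lead back to $e_0$. They carry $\iota^p$ to $\iota^{\pi(p)}$.
\end{enumerate}
Let $m\geq1$ be an integer, to be chosen shortly. Replace each node of the program, of type $t$ say, by the \emph{module}
$$G_t,\ G_{\bar t},\ G_t,\ \dots,\ G_{\bar t},\ G_t,$$
made of $m+1$ copies of $G_t$ and $m$ copies of $G_{\bar t}$, joined in series port by port. Like $G_t$, the module strictly carries $z\alpha$ to $z\omega$. The circuit $\bC$ is the disjoint union of the result and of the carousel $\mathbf U$ defined by $C_a=R_a$, $a\in\Sigma$. This carousel will be used only in Section~\ref{sec:AB}.

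Within one module, the copies of a given node of $G_t$ form a \emph{class} of size $m+1$, and the copies of a given node of $G_{\bar t}$ form a class of size $m$. The number $n_1$ of classes is moderate and does not depend on $N$, $m$ or $\pi$.

Every node of $\bC$ will receive a \emph{name} $q\in\Sigma^N$. After renormalization, the error of a node will depend on its name. We choose the names so that this dependence disappears on summing over classes.

Consider the following regular families indexed by $q\in\Sigma^N$, where $a$ runs over the labels:
\begin{itemize}
\item the routines and $\Rev^{\pm1}$, run on the addresses $q$, $aq$ and $\overline{aq}$;
\item stage (1) run on $\iota^{aq}$, and stage (3) run on $\iota^q$ from the input $a$;
\item a node $J^{-1}$ run on $\iota^{aq}$, and a node $J$ run on $\kappa^{aq}$.
\end{itemize}
For each of these families, each step $i$ and each branch of the circuit concerned, let $Q$ be the set of $q$ for which the $i$-th step is that branch. Let $\mathcal P$ be the set of the resulting pairs $(Q,\theta_i)$. It has $O(N^2)$ elements, since all branches of the table routine give the same pairs. Let $\mathcal F$ be the set of functions
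$$q\mapsto\mathbf 1_Q(q)\,\theta(q)^\mu,\qquad(Q,\theta)\in\mathcal P,\quad\mu\in\mathbb N^2,\quad|\mu|\le1/\ell,$$
where $\theta^\mu$ is a monomial in the two coordinates of $\theta$. This set depends neither on $m$ nor on $\pi$.

\begin{lema}\label{names}
If $A_0$ is large enough, there are $m\le\ell^{-4}$ and distinct names for the nodes of $\bC$ such that, for every $\varphi\in\mathcal F$, the sum of $\varphi$ over the names in a class depends only on the size of the class.
\end{lema}

\begin{proof}
The argument is a variant of the proof of the sunflower lemma \cite{ER}. Put $n_0=10^N$, $m_0=\ell^{-4}$ and $n_2=n_1(m_0+1)$. Choose $A_0$ so that $n_0>16n_2m_0^2$.

The \emph{sum} of a tuple of names is the vector $(\sum_q\varphi(q))_{\varphi\in\mathcal F}$. There are $O(N^2\ell^{-2})$ functions $\varphi$. Their values are dyadic, lie in $[-1,1]$, and have denominators $2^{O(N^2/\ell)}$. So tuples of length $m_0$ have at most $2^{O(N^4\ell^{-3})}\le2^{m_0}$ different sums. Let $\sigma(j)$ be the largest number of $j$-tuples with distinct entries that have a common sum. Then
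$$\sigma(0)=1,\qquad\sigma(j)\le n_0\,\sigma(j-1),\qquad\sigma(m_0)\ge(n_0/4)^{m_0}.$$

Call $j$ \emph{good} if there are $n_2$ pairwise disjoint such $j$-tuples with a common sum. Suppose that $j\le m_0$ is not good. Among the tuples with a given sum, take a maximal disjoint family. It involves at most $n_2m_0$ names, and every tuple with that sum contains one of them. Hence $\sigma(j)\le n_2m_0^2\,\sigma(j-1)$.

If at least half of the integers $1,\dots,m_0$ were not good, we would get $(n_0/4)^{m_0}\le(n_0n_2m_0^2)^{m_0/2}$, contrary to the choice of $A_0$. So two consecutive integers $m$ and $m+1$ are good. Take $n_1$ of the disjoint $m$-tuples. They meet at most $n_1m_0$ of the $n_2$ disjoint $(m+1)$-tuples, so at least $n_1$ of these remain. Use these tuples to name the classes, and give unused names to the boundedly many nodes of $\mathbf U$.
\end{proof}

The \emph{code} of a port of $\bC$ is $aq\in\Sigma^{N+2}$, where $a$ is its label and $q$ is the name of its node. We define $\pi$ to exchange the codes of any two ports joined by a wire, and to fix everything else. This completes the definition of $\bC$. There is no circularity, because the nodes, wires and names were chosen without reference to $\pi$.

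For a wire $e$, let $p(e)$ be the code of its input port if it has one, and the code of its output port otherwise. Put $\Theta_e=z\circ\iota^{p(e)}$.

\begin{prop}\label{self}
For every branch $(K,\alpha,\omega)$ of $\bC$ from $e$ to $e'$, a path in $\bC$ of moderate length, from $e_0$ to $e_0$, strictly carries $\Theta_e\alpha$ to $\Theta_{e'}\omega$, with small frames.
\end{prop}

\begin{proof}
Let $q$ be the name of the node, and let $a,a'$ be the labels of the two ports of the branch. The four stages of the program act by
$$\iota^{aq}\alpha\ \longmapsto\ \iota^q\alpha\ \longmapsto\ \iota^q\omega\ \longmapsto\ \iota^{a'q}\omega\ \longmapsto\ \iota^{\pi(a'q)}\omega,$$
with bounded frames. We have $aq=p(e)$ and $\pi(a'q)=p(e')$. Now replace nodes by modules and apply Lemma~\ref{gadget}(1).
\end{proof}

\section{Proof of Theorem~\ref{C}}\label{sec:C}

Let $X$ be a small error on $\bC$. Define the \emph{renormalized error} $\cR X$ by
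$$f^X_{b_j}\circ\dots\circ f^X_{b_1}\circ\Theta_e\alpha=\Theta_{e'}\omega\circ(\id+(\cR X)_b),$$
where $b_1,\dots,b_j$ is the path that Proposition~\ref{self} associates with $b$. Then $\cR0=0$, and $X$ induces $\cR X$. Let $(\cL X)_b$ be the response of the same path. By \eqref{bd}, the linear operator $\cL$ has moderate norm in $C^k$ and in $C^{2k}$.

We show that $\cL^3$ is negligible modulo coboundaries. Three kinds of errors appear.
\begin{itemize}
\item An error is \emph{trivial} if it equals $\delta Y+X'$, with $\|Y\|_{2k}$ moderate and $\|X'\|_k$ negligible.
\item An error is \emph{balanced} if its $C^k$ norm is moderate and, for each branch of each type, its sum over a class of nodes of that type depends only on the size of the class.
\item A \emph{wire error} has the form $X_b=\omega^*V_{e'}$, where $e'$ is the wire at which $b$ ends and the $V_{e'}$ are fields on $B$ of moderate $C^{2k}$ norm.
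\end{itemize}

\begin{lema}\label{bal}
If $X$ is trivial or balanced, then $\cL X$ is trivial.
\end{lema}

\begin{proof}
The error $\cL\delta Y$ is the coboundary of $(\Theta_e^*Y_{e_0})_e$. This settles the trivial case.

Let $X$ be balanced. Its sums over the classes of sizes $m+1$ and $m$ define two uniform errors $X^+$ and $X^-$ of moderate $C^k$ norm. We set them equal to zero on types with no class of that size.

A path through a module crosses all copies of $G_t$ along the same route and with the same frames, because each $G_{\bar t}$ undoes the preceding $G_t$. Their total contribution is therefore the response of a single $G_t$ to $X^+$. Likewise, the copies of $G_{\bar t}$ contribute the response of a single $G_{\bar t}$ to $X^-$, along the inverse branch. By Lemma~\ref{gadget}(2), the response of the module is $\omega^*Y-\alpha^*Y$ up to a negligible term, where $Y=Y(X^+)-Y(X^-)$.

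This field $Y$ is the same for all modules, so the sum along the program telescopes. Up to a negligible term, $\cL X$ is the coboundary of $((\iota^{p(e)})^*Y)_e$.
\end{proof}

\begin{lema}\label{dec}
If $\|X\|_{2k}$ is moderate, then $\cL X$ is the sum of a trivial error, a balanced error and a wire error. If $X$ is a wire error, the last summand can be omitted.
\end{lema}

\begin{proof}
Fix a branch $(K,\alpha,\omega)$ of a type. We study $\cL X$ on this branch as a function of the name $q$ of the node. Call \emph{elementary} a term of the form
\begin{equation}\label{elem}
\mathbf 1_Q(q)\,\big(\theta(q)+\gamma\big)^*U,\qquad(Q,\theta)\in\mathcal P.
\end{equation}
Here $\gamma$ is a bounded embedding, $U$ is a field of moderate $C^{2k}$ norm on $B$ or on some $K_s$, and neither depends on $q$.

By Jackson's theorem on simultaneous approximation \cite{BBL}, a $C^{2k}$ field $U$ on a fixed convex polygon is within $O(\ell^k)\|U\|_{2k}$, in the $C^k$ norm, of a polynomial of degree at most $1/\ell$. Replacing $U$ by this polynomial changes \eqref{elem} negligibly, and turns it into $\sum_{\varphi\in\mathcal F}\varphi(q)U_\varphi$ with fields $U_\varphi$ independent of $q$. By Lemma~\ref{names} we conclude:
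\begin{itemize}
\item[($*$)] An error given, for each branch of each type, by a moderate number of elementary terms is balanced up to a term that is negligible in $C^k$.
\end{itemize}

Cut the path of Proposition~\ref{self} into pieces. Each passage through a module is one piece, except for the table module of stage (4). That module is cut into its calls of the table and its gate, split and merge gadgets. Each piece has its own response $U$, of moderate $C^{2k}$ norm. It contributes to $\cL X$ the pullback of $U$ by the frame with which it is entered. For a piece other than a call, $U$ is determined by the position of the piece in $\bC$ and by the branch that it executes. There are three groups of pieces.

\smallskip
\emph{Pieces, other than calls, preceded by an even number of the calls of stage \textup{(4)}.} These include all of stages (1)--(3). Each of them executes a step of one of the regular families defining $\mathcal P$, run on an address made from $q$. Its frame is \eqref{reg} composed with a bounded embedding independent of $q$. Summing over the possible branches at that step, we get elementary terms. This includes the table module of stage (2): the branch that it executes is the one we have fixed, and its frame is $\iota^q$.

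\smallskip
\emph{Pieces, other than calls, preceded by an odd number of these calls.} The stored address is now $p(e')$. The contribution is $\omega^*Y_{e'}$, where $Y_{e'}$ is a field on $B$ of moderate $C^{2k}$ norm, given by a formula that involves only the code $p(e')$. Define $Y_e$ for every wire by the same formula. If $p(e)=aq$, then, as in the first group, $Y_e$ is a sum of elementary terms in $q$. Now
$$\omega^*Y_{e'}=(\delta Y)_b+\alpha^*Y_e,$$
and $p(e)$ is the code of an input port of our node. So this group contributes a coboundary and elementary terms.

\smallskip
\emph{The calls of stage \textup{(4)}.} The path through stage (4) depends only on $e'$. Its frames are obtained by composing $\omega$ with frames defined on all of $B$. So the calls contribute a wire error. Together with ($*$), this proves the first assertion.

\smallskip
Suppose now that $X$ is a wire error. Then the response of a call along the branch $p$ of the table has the form
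$$(\kappa^p)^*U+(\kappa^{\pi(p)})^*U',$$
with $U,U'$ independent of $p$ and of moderate $C^{2k}$ norm on $B$. Indeed, the gates before the table give the first term. The gates after it give a term of the second kind, and so does the table node, whose error is $(\kappa^{\pi(p)})^*V$ for a single field $V$. One of the codes $p,\pi(p)$ is that of the output port of our node, and the other is $p(e')$. So the two terms can be included in the first two groups, and no wire error remains.
\end{proof}

\begin{prop}\label{nil}
For every $C^{2k}$ error $X$ there are fields $Y_e$ such that
$$\|Y\|_{2k}\le\ell^{-A}\|X\|_{2k},\qquad\|\cL^3X-\delta Y\|_k\le\ell^{k-A}\|X\|_{2k}.$$
\end{prop}

\begin{proof}
Normalize $\|X\|_{2k}=1$ and work modulo trivial errors, using Lemmas~\ref{bal} and~\ref{dec}. Then $\cL X$ is a balanced error plus a wire error, so $\cL^2X$ is balanced, and so $\cL^3X$ is trivial.
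\end{proof}

We extend each $Y_e$ to a compactly supported field by a bounded extension operator, and mollify it at the scale $\ell^k$. The estimates persist. So we may assume that the $Y_e$ are $C^\infty$ on $\R^2$, and that they tend to zero with all derivatives when $\|X\|_{2k}\to0$.

\begin{proof}[Proof of Theorem~\ref{C}]
In what follows $X$ is small in $C^{2k}$. The threshold, and the constants $C$, may depend on $k$ and $\ell$.

The maps $\phi_i$ in \eqref{comp} satisfy $\|\phi_i-\id-\gamma_i^*X_{b_i}\|_{2k}\le C\|X\|_{2k}^2$, because the frames are smooth. Consider also a composition of a given number of maps $\id+U_i$, with $U_i$ small in $C^{2k}$ near $K$. It is within $2\sum\|U_i\|_{2k}$ of the identity in $C^{2k}$, and within $C\max\|U_i\|_{2k}^2$ of $\id+\sum U_i$ in $C^k$. With Proposition~\ref{self} and \eqref{sm}, this gives
\begin{align}
\|\cR X-\cL X\|_k&\le C\|X\|_{2k}^2,\label{quad}\\
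\|\cR X\|_{2k}&\le\ell^{-A}\|X\|_k+\ell^{k-A}\|X\|_{2k}.\label{LY}
\end{align}
Since the paths carry strictly, $\cR X$ is defined, and \eqref{LY} holds, on slightly larger polygons independent of $X$.

Take $Y$ from Proposition~\ref{nil}, and change coordinates on each wire by $h_e=\id+Y_e$. That is, define an error $X'$ by
$$\id+X'_b=(\omega^{-1}h_{e'}^{-1}\omega)\circ(\id+(\cR^3X)_b)\circ(\alpha^{-1}h_e\alpha).$$
Then $\cR^2X$ induces $X'$, by means of the maps $\Theta_eh_e$. By \eqref{quad} and the remark on compositions, $X'$ is within $C\|X\|^2_{2k}$ of $\cL^3X-\delta Y$ in $C^k$. Hence
$$\|X'\|_k\le\ell^{k-A}\|X\|_{2k},\qquad\|X'\|_{2k}\le\ell^{-A}\|X\|_{2k}.$$
Put $X^1=\cR X'$. It is induced by $X$, and \eqref{LY} yields
$$\|X^1\|_{2k}\le\ell^{k-A}\|X\|_{2k}.$$

Now choose $k\ge A+1$ for all the constants $A$ of the proof, and put $r_0=2k$. Then fix $\ell$ small, and finally $\varepsilon$ small. We get $\|X^1\|_{r_0}\le\frac12\|X\|_{r_0}$ whenever $\|X\|_{r_0}<\varepsilon$. Iteration gives the sequence $X^j$.

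For the last assertion we use induction on $r>r_0$. Suppose that $X$ is $C^r$ and that $X^j\to0$ in $C^{r-1}$. In the $r$-th derivative of a composition, the $r$-th derivatives of the factors appear linearly. So for a $C^r$ error $U$ tending to zero in $C^{r-1}$, formula \eqref{comp} gives
$$\|D^r(\cR U)_b\|_0\le\Big(\sum_i\|(D\gamma_i)^{-1}\|_0\,\|D\gamma_i\|_0^r+o(1)\Big)\|D^rU\|_0+o(1).$$
The frames are small, so the sum is at most $\ell^{k-A}\le\frac12$ for every $r\ge k$. The changes of coordinates tend to the identity in $C^\infty$. It follows that $\|D^rX^{j+1}\|_0\le\frac12\|D^rX^j\|_0+o(1)$ as $j\to\infty$. Hence $X^j\to0$ in $C^r$.
\end{proof}

\section{Proof of Theorem~\ref{A} and Theorem~\ref{B}}\label{sec:AB}

The carousel $\mathbf U$ executes any word stored in its address. So universality reduces to the density of words.

\begin{lema}\label{dense}
Every orientation-preserving $C^\infty$ embedding $\Phi:\mathbb D\to\R^2$ is a $C^\infty$ limit of words in $\Sigma$ defined on $\mathbb D$.
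\end{lema}

\begin{proof}
Let $\mathfrak g$ be the set of smooth vector fields on $\R^2$ whose time-$t$ maps, for all $t$ and on every compact set where they are defined, are $C^\infty$ limits of words. It contains $\partial_x$, $x\partial_y$, $y\partial_x$ and $y^2\partial_y$. Indeed, at dyadic times their flows are powers of conjugates of $T$, $S$ and $P$ by words in $H^{\pm1}$ and $J^{\pm1}$.

By the Lie--Trotter formulas for the flows of sums and brackets, which converge with all derivatives on compact sets, $\mathfrak g$ is a Lie algebra. It is also closed under $C^\infty$ convergence on compact sets. By Lemma~\ref{lie} it contains all polynomial fields, hence all smooth fields.

The embedding $\Phi$ is isotopic to the inclusion, so it is the time-one map of a compactly supported time-dependent field \cite[Chapter 8]{Hirsch}. Freezing this field on short time intervals approximates $\Phi$ by compositions of flows.
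\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Inside an oriented open disc of $M$, choose orientation-preserving embeddings $\chi_e:\R^2\to M$ with disjoint images, one for each wire of $\bC$. A branch $b$ from $e$ to $e'$ gives an orientation-preserving embedding $\chi_{e'}f_b\chi_e^{-1}$ of a small smooth disc around $\chi_e(\alpha(K))$. These finitely many discs can be taken pairwise disjoint, with pairwise disjoint images. By the isotopy theorem for discs \cite[Chapter 8]{Hirsch}, the embeddings extend to a $C^\infty$ diffeomorphism $f$ of $M$ isotopic to the identity.

Each $g$ close to $f$ defines an error $X$ by $\chi_{e'}^{-1}g\chi_e=f_b^X$ on $\alpha(K)$. Let $\mathcal U$ be a $C^{r_0}$-open neighbourhood of $f$ on which $\|X\|_{r_0}<\varepsilon$.

Let $g\in\mathcal U$ be of class $C^r$. By Lemma~\ref{dense}, it suffices to approximate $[w]$ for a non-empty word $w$ defined on $\mathbb D$. Apply the first part of Lemma~\ref{rescale} with a small scale $\ell'$, depending on $w$, in place of $\ell$, and put $\lambda'=\ell'\id$. We obtain a word $u$ with $[u]\circ\lambda'=\lambda'\circ[w]$ on $\mathbb D$, whose frames take values in $\frac13B$.

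Regard $u$ also as an address. By Lemma~\ref{routine}, each turn of $\mathbf U$ applies the first letter of the address and moves that letter to the end. After as many turns as $u$ has letters, the address is $u$ again. So a closed path in $\mathbf U$ carries $\gamma=\iota^u\lambda'$, restricted to $\mathbb D$, to $\gamma\circ[w]$. It does so strictly, because $\frac13B\subset\operatorname{int}K_s$ and the frames of one turn are open maps.

Let $X^j$ be given by Theorem~\ref{C}. For large $j$ this path, perturbed by $X^j$, is defined on $\gamma(\mathbb D)$. In the coordinate $\gamma$ it converges to $[w]$ in $C^r$. Since $X$ induces $X^j$, it is a renormalized iterate of $g$, with a chart of the form $\chi_e\circ\Theta\circ\gamma$ for some $C^\infty$ diffeomorphism $\Theta$ of $\R^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Suppose first that $M$ is a surface, and let $g\in\mathcal U$. Given $j$, choose an orientation-preserving embedding of $\mathbb D$ which has, in the interior of $\mathbb D$, $j$ hyperbolic sinks and $j$ disjoint Plykin attractors \cite{Ply}. These persist under $C^1$-small perturbations. By Theorem~\ref{A}, some iterate of $g$ has $j$ sinks and $j$ disjoint non-trivial hyperbolic attractors.

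The $g$-orbit of each of them is an attractor of $g$ of the same kind. By the spectral decomposition \cite{Bowen}, a hyperbolic attractor of $g$ splits into a bounded number of attractors of $g^i$, independently of $i$. As $j$ is arbitrary, $g$ has infinitely many attractors of each kind.

Now let $d=\dim M\ge3$. Let $f$ be the diffeomorphism of $S^2$ constructed above, and embed $S^2\times\R^{d-2}$ in a ball of $M$. Since $f$ is isotopic to the identity, there is $F\in\Diff^\infty(M)$ with $F(x,y)=(f(x),cy)$ near $S^2\times\{0\}$. We take $c>0$ so small that this sphere is $r_0$-normally contracting. By \cite[Theorem 4.1]{HPS}, every $G$ that is $C^{r_0}$-close to $F$ has a normally contracting invariant $C^{r_0}$ sphere, on which it is $C^{r_0}$-conjugate to a map $C^{r_0}$-close to $f$. That map lies in $\mathcal U$, and its sinks and hyperbolic attractors give sinks and hyperbolic attractors of $G$.

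In both cases we have a $C^{r_0}$-open set containing a $C^\infty$ map. It meets $\Diff^r(M)$ in a non-empty open set for every $r\ge r_0$. Finally, each non-trivial hyperbolic attractor of a $C^2$ diffeomorphism supports a physical measure of positive entropy \cite{Bowen}, and disjoint attractors give different measures.
\end{proof}

\end{document}
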